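\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\Q}}\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}\newcommand{\n}{\mathfrak n}\newcommand{\cc}{\mathfrak c}
\newcommand{\HH}{\mathrm H}\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}\newcommand{\cP}{\mathcal P}
\newcommand{\sC}{\mathscr C}\newcommand{\sL}{\mathscr L}\newcommand{\sF}{\mathscr F}\newcommand{\sI}{\mathscr I}
\newcommand{\PP}{\mathrm P}\newcommand{\bM}{\mathbf M}\newcommand{\fE}{\mathfrak E}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\Harm}{Harm}\DeclareMathOperator{\Frob}{Frob}
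\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Plectic Stark--Heegner points over function fields]{Algebraicity of plectic Stark--Heegner points\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fornea and Gehrmann attached to an elliptic curve, a quadratic extension and $r$ inert primes of multiplicative reduction an element of a tensor product of $r$ groups of local points. They conjectured that it is a determinant of global points whenever the rank is at least $r$. We prove this, with algebraic coefficients, over global function fields of odd characteristic and for every $r$. The resulting element of the $r$-th exterior power of the Mordell--Weil group satisfies a Gross--Zagier formula for the $r$-th derivative of the $L$-function, and it is non-zero exactly when the Selmer rank is $r$.
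\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $A_{/F}$ be an elliptic curve over a global field and $E/F$ a quadratic extension. In analytic rank one, a Heegner point has two virtues: it is an explicit element of $A(E)$, and its height computes $L'(A/E,1)$ (\cite{GZ}, \cite{RT}, \cite{Qiu}). In rank $r\ge2$ one hopes for an explicit element of $\wedge^rA(E)$ whose height computes the $r$-th derivative. Two constructions go part of the way:
\begin{itemize}
\item over function fields, Yun and Zhang \cite{YZ} express the $r$-th derivative as the self-intersection of a cycle. This cycle lives on a moduli stack of shtukas rather than in the Mordell--Weil group;
\item over number fields, Fornea and Gehrmann \cite{FG}, guided by the plectic conjectures \cite{NS}, define a \emph{plectic Stark--Heegner point} by $p$-adic integration. They conjecture that it comes from $\wedge^rA(E)$ when the rank is at least $r$, and that it vanishes when the rank is larger.
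\end{itemize}
For $r\ge2$, algebraicity was proved in \cite{FG2} for one Frobenius eigencomponent, in a polyquadratic situation where the $r$ points are Heegner points on $r$ quadratic twists. For CM extensions, Fornea \cite{For} showed under some hypotheses that one of the $r$ factors comes from global Galois cohomology.

In this article we carry out the construction of \cite{FG} over function fields, and show that the point it produces has both virtues in arbitrary rank.

\subsection{Elliptic curves of higher rank}
From now on $F$ is a global function field of characteristic $p>2$. We assume that the conductor of $A$ is unramified in $E$ and has a factorization into coprime divisors
\[
\mathfrak f_A=\p_1\cdots\p_r\cdot\n^+\cdot\n^-,\qquad r\ge1.
\]
Here $S=\{\p_1,\dots,\p_r\}$ is a set of $r$ inert places, $\n^+$ is supported on split places, and $\n^-$ is a product of an even number of distinct inert places. Let $\chi$ be a character of $\Gal(E_\cc/E)$, where $E_\cc$ is the ring class field of a conductor $\cc$ prime to $\mathfrak f_A$.

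Fix embeddings of $\Qb$ in $\mathbb C$ and $\Qb_p$. Put $A(E_\cc)^\chi=(A(E_\cc)\otimes\Qb(\chi))^{\Gal(E_\cc/E)}$, and define the $\Qb_p$-vector space $\Sel(\chi)$ in the same way from $\varprojlim_n\Sel_{p^n}(A/E_\cc)$. Their dimensions and the order of vanishing of $L(A/E,\chi,s)$ at $s=1$ satisfy $r_{\rm alg}\le r_{\rm sel}\le r_{\rm an}$.

Let $\widehat A(E_\p)$ be the $p$-adic completion of $A(E_\p)$. The places of $S$ split completely in $E_\cc$, so embeddings $\iota_\p\colon E_\cc\to E_\p$ give a map
\[
\det\colon\wedge^r\Sel(\chi)\longrightarrow\widehat A(E_S):=\Big(\widehat{\bigotimes}_{\p\in S}\widehat A(E_\p)\Big)\otimes_{\Z_p}\Qb_p
\]
sending $y_1\wedge\dots\wedge y_r$ to $\det(\iota_{\p_j}(y_i))$. The plectic Stark--Heegner point $\PP^\chi_A\in\widehat A(E_S)$ is a sum of $r$-fold multiplicative integrals at CM points, weighted by $\chi$ (Definition \ref{def:P}).

\subsection{Algebraicity and the Gross--Zagier formula}
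We extend the N\'eron--Tate pairing $\langle\,,\rangle$ relative to $E$ bilinearly, and then to exterior powers by taking determinants.

\begin{thmx}[Theorem \ref{thm:A}]
Suppose $r_{\rm alg}\ge r$. There is a unique element $w_A^\chi\in\wedge^rA(E_\cc)^\chi$ such that $\PP_A^\chi=\det(w_A^\chi)$. Moreover
\[
\big\langle w_A^\chi,w_A^{\chi^{-1}}\big\rangle=\pm\,C_\chi\cdot\frac{L^{(r)}(A/E,\chi,1)}{r!},
\]
where $C_\chi\in\Q(\chi)^\times$ is the constant \eqref{eq:C} and the sign depends only on $r$. The point $\PP^\chi_A$ is non-zero if and only if $r_{\rm an}=r$.
\end{thmx}

\begin{thmx}[Theorem \ref{thm:B}]
Suppose $r_{\rm sel}\ge r$. Then $\PP_A^\chi$ lies in $\det(\wedge^r\Sel(\chi))$, and
\[
\PP_A^\chi\ne0\quad\iff\quad r_{\rm sel}=r.
\]
\end{thmx}

\noindent These are the function field forms of the conjectures of (\cite{FG}, Section 1.4) on algebraicity, Shimura reciprocity and the rank. No hypothesis is made on the Tate--Shafarevich group, on $\mu$-invariants or on primitivity. The character may be trivial, and $A$ need not be semistable.

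\begin{remark}
Three limitations should be noted.
\begin{itemize}
\item Nothing is proved here over number fields.
\item The coefficients of $w^\chi_A$ lie in an at most quadratic extension of $\Q(\chi)$, viewed inside $\Qb_p$. We do not show that they lie in $\Q(\chi)$, as the formulation in \cite{FG} would require.
\item Fornea and Gehrmann also predict, for primitive $L$-functions, that $r_{\rm alg}=r$ implies $\PP^\chi_A\neq0$. By Theorem B this is \emph{equivalent} to the finiteness of the $\chi$-part of the $p$-primary Tate--Shafarevich group, which we do not prove.
\end{itemize}
\end{remark}

\subsection{Outline of the proof}
The argument has three steps.

\subsubsection{Leading terms.}
As in (\cite{FG}, Theorem A), the $r$-th derivative of an anticyclotomic $p$-adic $L$-function computes one of the $2^r$ Frobenius eigencomponents of $\PP_A^\chi$, the minus part. We compare the $p$-adic $L$-function with the determinant of a Selmer complex \cite{Nek}. This gives a leading term formula of the shape predicted in \cite{MTT} and \cite{BD}, up to a scalar. The scalar can be read off in the constant field direction, where the $p$-adic $L$-function is the complex one. This use of constant extensions goes back to Tan \cite{Tan95}.

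Tan, Trihan and Tsoi \cite{TTT} make such a comparison for semistable curves, first along constant extensions and then in general under a hypothesis on $\mu$-invariants. We follow their first step (Proposition \ref{prop:line}), and avoid the hypothesis by allowing ramification at auxiliary anomalous places (Theorem \ref{thm:div}).

\subsubsection{The other eigencomponents.}
Using Drinfeld modular curves we show that $\PP_A^\chi$ is global in each variable separately (Proposition \ref{prop:global}). This is a counterpart of the result of \cite{For}, which develops an idea of Darmon. In characteristic $p$ a global class is determined by one localization (cf.\ \cite{PV}, \cite{GT}). It follows that the minus part determines the whole point when $\chi^2\neq1$.

\subsubsection{Quadratic characters.}
When $\chi^2=1$ the minus part can vanish although the point does not. However, there are anticyclotomic $\Z_p^d$-extensions for every $d$. Hence $\chi$ is a $p$-adic limit of non-quadratic characters \emph{of the same Selmer rank}, and we conclude by continuity.

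\section{Notations and setup}
We write $\OO$ for the ring of integers of a large enough finite extension of $\Q_p$ and $\varpi$ for a uniformizer. The Pontryagin dual of a module $M$ is $M^*$, and its twist by a character is $M(\psi)$.

\medskip\noindent\textbf{A function field.}
We fix a separable closure $F^s\supset E$ and embeddings $F^s\to E_v^s$ extending the $\iota_\p$. They give decomposition and inertia groups $\Gal_E\supset\Gal_v\supset I_v$. Let $\F$ be the constant field of $E$, and define $\deg\colon\A_E^\times\to\Z$ by $|x|=|\F|^{-\deg x}$. The residue field at $v$ has $Nv$ elements. The quadratic character of $E/F$ is $\eta$, and $\sigma_\p$ generates $\Gal(E_\p/F_\p)$.

\medskip\noindent\textbf{An elliptic curve.}
For $\p\in S$ we identify $A(E_\p)$ with $E_\p^\times/q_\p^\Z$, where $q_\p\in F_\p^\times$. We put $a_\p=1$ if the reduction over $F_\p$ is split and $a_\p=-1$ otherwise. The Verschiebung $A^{(p)}\to A$ is induced by the identity of $E_\p^\times$. It multiplies heights by $p$ and divides $\ord_\p(q_\p)$ by $p$, so both theorems are compatible with it. We may therefore assume
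\[
j(A)\notin F^p.
\]
Let $\rho\colon\Gal_F\to\Z_p^\times$ give the action on the \'etale quotient of $A[p^\infty]$. The connected part of $A[p^n]$ is $A[p^n]^0=\mu_{p^n}(\rho^{-1})$.

\medskip\noindent\textbf{Local points.}
Let $W_\p$ be the module of continuous homomorphisms $\ell\colon E_\p^\times\to\Z_p$ with $\ell(q_\p)=0$, and $W_\p^-$ the submodule of those trivial on $F_\p^\times$. Put $W=\prod_{\p\in S}W_\p$ and $W^-=\prod_{\p\in S}W_\p^-$. Elements of $\widehat A(E_S)$ are the same as multilinear forms on $W$ with values in a finitely generated $\Z_p$-submodule of $\Qb_p$.

\medskip\noindent\textbf{Algebraic groups.}
Let $B\supset E$ be the quaternion algebra over $F$ of discriminant $\n^-$. Put $G=B^\times/F^\times$, $T=E^\times/F^\times$ and $[T]=T(F)\backslash T(\A)$. Characters of $[T]$ are called anticyclotomic. By Drinfeld and Jacquet--Langlands, $A$ corresponds to a cuspidal representation $\pi$ of $G(\A)$, which we take with rational coefficients.

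For $\p\in S$ we identify $B_\p$ with $\mathrm{End}_{F_\p}(E_\p)$, so that $\mathbb P^1(F_\p)=T_\p$. Let $\St_\p$ be the module of locally constant functions $\mathbb P^1(F_\p)\to\Z$ modulo constants, twisted by $\epsilon_\p(g)=a_\p^{\ord_\p\det g}$. Then $\pi_\p=\St_\p\otimes\Q$. We give $T_\p$ volume one and use the invariant pairing
\[
(f,f')_\p=\frac12\iint\frac{(f(x)-f(y))(f'(x)-f'(y))}{d(x,y)^2}\,dx\,dy,
\]
where $d$ is the chordal metric on $\mathbb P^1(F_\p)$.

\medskip\noindent\textbf{Test vectors.}
Fix rational invariant pairings and Haar measures at the other places. For a finite order anticyclotomic character $\psi$ and pure tensors $\phi,\phi'$, the Waldspurger formula (\cite{CW}; \cite{Qiu}, Section 1.2) reads
\begin{equation}\label{eq:W}
\int_{[T]}\psi\phi\cdot\int_{[T]}\psi^{-1}\phi'=\Omega\cdot L(A/E,\psi,1)\prod_v\sI_v(\phi_v,\phi'_v;\psi_v).
\end{equation}
Here $\Omega\in\Q^\times$ is explicit and independent of $\psi,\phi,\phi'$, and
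\[
\sI_v(\phi_v,\phi'_v;\psi_v)=\frac{L(1,\eta_v)L(1,\pi_v,\mathrm{ad})}{\zeta_v(2)L(\frac12,\pi_v,\psi_v)}\int_{T_v}(t\phi_v,\phi_v')_v\psi_v(t)\,dt.
\]
By Tunnell--Saito, $\Hom_{T_v}(\pi_v,\chi_v^{-1})$ is a line for $v\notin S$. So there is a pure tensor $\phi^S=\otimes_{v\notin S}\phi_v$ with all $\sI_v(\phi_v,\phi_v;\chi_v)\ne0$. We fix any such vector; \cite{FG} uses the newvector. Put
\begin{equation}\label{eq:C}
C^0_\chi=\Omega\prod_{v\notin S}\sI_v(\phi_v,\phi_v;\chi_v)\prod_{\p\in S}\frac1{N\p+1},\qquad C_\chi=\frac{C_\chi^0}{\prod_{\p\in S}\ord_\p(q_\p)},
\end{equation}
where $N\p$ is computed in $F$. Rescaling $\phi^S$ does not affect the theorems.

\section{Global classes}
\subsection{Flat cohomology}
\begin{lemma}\label{lem:inj}
Let $F'\supseteq F^s$ be a field separable over $F$. Then $A(F')$ and $A(F')/A(F^s)$ have no $p$-torsion. In particular $A(F^s)\otimes M\to A(F')\otimes M$ is injective for every finite abelian $p$-group $M$.
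\end{lemma}
\begin{proof}
A point $y\in A(F')$ of order $p$ would give $A\cong(A/\langle y\rangle)^{(p)}$, hence $j(A)\in F'^p\cap F=F^p$. If $py\in A(F^s)$, then $y$ is both algebraic and separable over $F$.
\end{proof}

Let $F'/F$ be separable and $M$ a finite $\Gal_{F'}$-module killed by $p^n$. By the lemma and the Kummer sequence,
\begin{equation}\label{eq:flat}
\HH^i_{\rm fl}(F',A[p^n]\otimes M)=\HH^{i-1}(\Gal_{F'},A(F'^s)\otimes M).
\end{equation}
Thus $\HH^0_{\rm fl}$ vanishes, and over a global field $\HH^1_{\rm fl}$ \emph{injects into its localization at any single place}. Write $\cH(M)$ and $\cH_v(M)$ for $\HH^1_{\rm fl}$ over $E$ and $E_v$, and $\cP(M)$ for the restricted product of the $\cH_v(M)$. Local duality (\cite{Mil}, Theorem III.6.10) and the Poitou--Tate sequence \cite{Ces} now simplify to the following statements:
\begin{itemize}
\item the local and global groups $\HH^2_{\rm fl}$ vanish;
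\item $\cH(M)$ is discrete and cocompact in $\cP(M)$, and its annihilator under the sum of the local Tate pairings is $\cH(M^*)$.
\end{itemize}
For a continuous character $\psi\colon\Gal_E\to\OO^\times$ we put $\cH(\psi)=\big(\varprojlim_n\cH(\OO/p^n(\psi))\big)\otimes_\OO\Qb_p$. We use the same convention for all other functors of $M$.

\subsection{The minus part}
\begin{definition}
Let $\psi$ be anticyclotomic and trivial on $T_S$. An element of $\widehat A(E_\p)\otimes\Qb_p\subset\cH_\p(\psi)$ is \emph{$\psi$-global} if it comes from $\cH(\psi)$. An element of $\widehat A(E_S)$ is \emph{$\psi$-global} if fixing any $r-1$ of its arguments gives a $\psi$-global element.
\end{definition}

\begin{lemma}\label{lem:minus}
Suppose $\psi^2\neq1$. A $\psi$-global element of $\widehat A(E_\p)\otimes\Qb_p$ vanishing on $W_\p^-$ is zero. So is a $\psi$-global element of $\widehat A(E_S)$ vanishing on $W^-$.
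\end{lemma}
\begin{proof}
If $x$ vanishes on $W_\p^-$, then $\sigma_\p x=\pm x$. Conjugation inverts $\psi$, so $x$ is also $\psi^{-1}$-global. By Lemma \ref{lem:inj}, a multiple of $x$ lies in the torsion-free module $\varprojlim A(F^s)\otimes\OO/p^n$, and $\Gal_E$ acts on it through both $\psi$ and $\psi^{-1}$. Hence $x=0$. The second claim follows by replacing $W_\p^-$ with $W_\p$ one variable at a time.
\end{proof}

\section{Plectic Stark--Heegner points}
In this section $R=\Z/p^n$. An integer is called \emph{uniform} if it is non-zero and independent of $n$ and of $\ell\in W$.

\subsection{Breuil's extensions}
For $\ell\in W_\p$, consider pairs $(\Phi,m)$ with $m\in R$ and $\Phi\colon E_\p^\times\to R$ locally constant, such that $\Phi(ax)=\Phi(x)+m\ell(a)$ for $a\in F_\p^\times$. Let $\fE_\ell$ be the $G_\p$-module of such pairs modulo constant functions, twisted by $\epsilon_\p$. It is a smooth extension
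\[
0\longrightarrow\St_\p\otimes R\longrightarrow\fE_\ell\longrightarrow R(\epsilon_\p)\longrightarrow0,
\]
and $v_\ell=(\ell,1)$ is fixed by $T_\p$. These are the push-outs along $\ell$ of the objects of (\cite{FG}, Section 4.3).

Choose a compact open $K^S\subset G(\A^S)$ which fixes $\phi^S$, lies in the kernel of $\eta\circ\mathrm{nrd}$, and has a pro-$p$ factor. Let $\cA(R)$ be the smooth $G_S$-module of $R$-valued functions on $G(F)\backslash G(\A)/K^S$. A subscript $\pi$ denotes the eigenspace for the spherical Hecke operators outside $S$. The module $\St_S=\otimes_{\p\in S}\St_\p$ is cyclic, and a cusp form takes finitely many values. So after rescaling $\phi^S$ we obtain
\[
c\colon\St_S\longrightarrow\cA(\Z)_\pi,\qquad v\mapsto v\otimes\phi^S,
\]
which extends to continuous functions by $p$-adic continuity.

Fix a place $v_0$ outside the level and put $\theta=T_{v_0}^2-(1+Nv_0)^2$. It acts on $\pi$ by a non-zero integer. It kills every function invariant under some $\mathrm{SL}_2(F_\p)$, because such a function factors through the reduced norm by strong approximation.

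\begin{lemma}\label{lem:uniq}
For $\p\in S$ let $V'_\p\subseteq V_\p$ be $R[G_\p]$-modules with quotient $0$ or $R(\epsilon_\p)$. A uniform integer kills every $G_S$-map $\otimes V_\p\to\cA(R)_\pi$ vanishing on $\otimes V_\p'$.
\end{lemma}
\begin{proof}
The quotient of the two tensor products has a filtration of length less than $2^r$ such that some $\mathrm{SL}_2(F_\p)$ acts trivially on each graded piece. Apply $\theta$ once for each piece.
\end{proof}

\subsection{Modular curves}\label{sec:curves}
Single out a place $\infty\in S$ and put $S'=S\setminus\{\infty\}$. Twisting by $\eta$ changes the sign of $a_\infty$, but changes neither $A_{/E}$ nor the restriction of a function to $T(\A)$. So we may assume $a_\infty=1$ when arguing at $\infty$.

Let $K=K^SK_{S'}$ with $K_{S'}$ open in $\prod_{\p\in S'}\mathrm{PGL}_2(\OO_\p)$. The double cosets in $G(F)\backslash G(\A^\infty)/K$ give finitely many arithmetic groups $\Delta$. They act on the tree of $G_\infty$ without inversion and with finite unipotent stabilizers. Each quotient is a finite graph with finitely many half-lines attached, along which the stabilizers increase without bound (\cite{Ser}, II.2). There are no half-lines unless $B$ is split.

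Let $Y_K$ be the sum of the first homology groups of these graphs. Put $\Harm_K(R)=\Hom_{G_\infty}(\St_\infty,\cA(R))^K$; this is the module of invariant harmonic cochains. Multiplying the coefficient of an edge $e$ by $|\Delta_e|$ embeds $Y_K$ as a lattice in the cuspidal part of $\Harm_K(\Q)$.

Let $X_K$ be the compactified modular curve over $F$ of $B$-elliptic sheaves with pole $\infty$ and level $K$, and let $J_K$ be its Jacobian. We use the following standard facts (\cite{Dr}, \cite{LRS}, \cite{BS}, \cite{MD}, \cite{GR}, \cite{Lon}; see also \cite{Qiu}, Sections 2 and 3). They are compatible with Hecke correspondences.
\begin{itemize}
\item[(U1)] Over $F_\infty$ and away from the cusps, $X_K$ is $G(F)\backslash(\mathscr H\times G(\A^\infty)/K)$, where $\mathscr H$ is Drinfeld's upper half plane.
\item[(U2)] Over $F_\infty$ we have $J_K=\Hom(Y_K,\mathbb G_m)/Y_K$. The divisor $[z]-[z']$ maps to the character sending $\varphi\in Y_K$ to the multiplicative integral of $(t-z)/(t-z')$ against $\varphi$. The periods of $\varphi$ are the values obtained for $z\in\Delta z'$.
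\item[(U3)] For $\varphi\in(Y_K)_\pi$, evaluation at a multiple of $\varphi$ is a homomorphism $J_K\to A$ defined over $F$. We rescale $\phi^S$ so that no multiple is needed for $\varphi\in c(\St_{S'})$.
\item[(U4)] Let $\tau\in\mathscr H(E_\infty)$ be the kernel of multiplication $E_\infty\otimes_{F_\infty}E_\infty\to E_\infty$. The points $[\tau,g]$ are defined over abelian extensions of $E$, and $\rec(t)[\tau,g]=[\tau,t^\infty g]$ for $t\in T(\A)$.
\end{itemize}
We normalize the Artin map so that (U4) holds. The theory is uniform in $\infty$, so one normalization serves all places of $S$.

\begin{lemma}\label{lem:harm}
The maps $Y_K/p^n\to\Harm_K(R)$ are injective. If $S'\neq\emptyset$, their direct limit over $K_{S'}$ is bijective.
\end{lemma}
\begin{proof}
The first step follows Teitelbaum \cite{Tei}. Call a cycle on the quotient graph, with possibly infinite support, a flow. We claim that multiplication by $|\Delta_e|$ identifies $R$-valued flows with $\Harm_K(R)$.

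Call a vertex or edge stable if its stabilizer is trivial. The stabilizer of an unstable vertex $x$ fixes exactly one end, hence fixes the edge $e(x)$ leading towards it. Every unstable edge is $e(x)$ for a unique $x$. For flows and harmonic cochains alike, the relation at $x$ contains the value on $e(x)$ with coefficient one, so it expresses this value through the other edges at $x$. This recursion terminates, since otherwise a non-trivial unipotent element would fix two ends. Hence both modules consist of the functions on stable edges satisfying the relations at stable vertices. This proves the claim.

Now $Y_K/p^n$ is the module of finitely supported flows. Passing to a normal subgroup $\Delta'\subset\Delta$ of deeper level multiplies a flow by $[\Delta_e:\Delta'_e]$. For a deep enough level, $p^n$ divides this index far out on every half-line.
\end{proof}

\subsection{Lifting the automorphic form}
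\begin{proposition}\label{prop:lift}
There is a uniform integer $m$ such that, for all $\ell\in W$, the map $mc$ extends to a $G_S$-map $\widehat c_{\ell,n}\colon\otimes_{\p\in S}\fE_{\ell_\p}\to\cA(R)_\pi$.
\end{proposition}
\begin{proof}
As in (\cite{FG}, Section 4.5), we extend at one place $\infty$ at a time. Suppose $f\colon\St_\infty\otimes V\to\cA(R)_\pi$ extends a uniform multiple of $c$. Here $V=\otimes_{\p\in S'}V_\p$, and each $V_\p$ is $\St_\p\otimes R$ or $\fE_{\ell_\p}$. Put $H^i_K=\bigoplus_\Delta\HH^i(\Delta,R)$ and $H^i=\varinjlim H^i_K$.

The obstruction to extending a harmonic cochain to $\fE_{\ell_\infty}$ is a boundary map $\partial\colon\Harm_K(R)\to H^1_K$. The element $gv_{\ell_\infty}-v_{\ell_\infty}$ is the function $\ell_\infty((t-g\tau)/(t-\tau))$. So for $\varphi\in Y_K$, the class $\partial\varphi$ is obtained by applying $\ell_\infty$ to the periods of $\varphi$. By (U3) and $\ell_\infty(q_\infty)=0$, the map $\partial f\colon V\to H^1_\pi$ vanishes on $\St_{S'}$.

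The quotient $V/\St_{S'}$ is filtered by tensor products of Steinberg modules and at least one character. Each is generated by a vector fixed by a product $K_{S'}$ of Iwahori subgroups and at least one $\mathrm{PGL}_2(\OO_\p)$. Fix such a $K$. By Hochschild--Serre, the cokernel of $H^1_K\to(H^1)^K$ embeds in $\HH^2(K_{S'},H^0)$, which is killed by $\theta$. Further, $\bigoplus\Delta^{\rm ab}$ is an extension of $Y_K$ by a group killed by $p$. As $\pi$ has no $K$-fixed vector, strong multiplicity one gives a Hecke operator $\theta'$ that kills $Y_K$ but not $\pi$. Hence $p\theta\theta'$ kills $(H^1)^K$, and a uniform integer kills $\partial f$.

After scaling, each $f(\cdot\otimes v)$ therefore extends to $\fE_{\ell_\infty}$. The extension is unique up to a function killed by $\theta$. Applying $\theta$ makes it canonical, hence equivariant for $G_{S'}$ and for the Hecke operators.
\end{proof}

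By Lemma \ref{lem:uniq} we may enlarge $m$ so that the $\widehat c_{\ell,n}$ are compatible in $n$. We obtain uniformly bounded functions
\[
\Phi_\ell=m^{-1}\lim_n\widehat c_{\ell,n}(\otimes v_{\ell_\p})\colon\ G(F)\backslash G(\A)/T_SK^S\longrightarrow\Q_p.
\]
The same lemma shows that $\Phi_\ell$ depends linearly and $G(\A^S)$-equivariantly on $\phi^S$. Applied to $V_\p=R[G_\p]$, mapped to $\fE_{\ell_\p}$ by $g\mapsto gv_{\ell_\p}$, it shows that $\Phi_\ell$ is multilinear in $\ell$. For $\ell\in W^-$ the extensions split, and
\begin{equation}\label{eq:split}
\Phi_\ell=c(\otimes\ell_\p).
\end{equation}

\begin{definition}\label{def:P}
The \emph{plectic Stark--Heegner point} $\PP^\chi_A\in\widehat A(E_S)$ is given by the finite sum
\[
\PP_A^\chi(\ell)=\int_{[T]}\chi(t)\Phi_\ell(t)\,dt.
\]
\end{definition}
\noindent This is the definition of (\cite{FG}, Section 4.4) in cohomological degree zero.

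\begin{lemma}\label{lem:conj}
There is $\zeta\in\Q(\chi)^\times$ such that $\PP_A^{\chi^{-1}}(\ell)=\zeta\cdot\PP_A^\chi((\ell_\p\circ\sigma_\p)_\p)$ for all $\ell\in W$.
\end{lemma}
\begin{proof}
Choose $j\in G(F)$ with $j^{-1}tj=t^{-1}$ on $T$. Then $\int\chi^{-1}\Phi_\ell=\int\chi\cdot j\Phi_\ell$, and $j_\p$ sends $v_{\ell_\p}$ to $\pm v_{\ell_\p\circ\sigma_\p}$. As a function of $\phi^S$, the number $\PP^\chi_A(\ell)$ is a multiple of the unique $\chi^{-1}$-equivariant functional $l$ on $\pi^S$, which is defined over $\Q(\chi)$. So $\zeta=\pm l(j\phi^S)/l(\phi^S)$. Both terms are non-zero, because $\prod_{v\notin S}\sI_v(\phi_v,\phi_v;\chi_v)$ is a multiple of their product.
\end{proof}

\subsection{Globality in each variable}
Fix $\infty\in S$ and $\ell_\p\in W_\p$ for $\p\in S'$. For $g\in G(\A^\infty)$ define $x(g)\in\widehat A(E_\infty)\otimes\Q$ by $\ell_\infty(x(g))=\Phi_\ell(g)$.

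\begin{proposition}\label{prop:global}
There is a uniform integer $m$ such that $mx(g)\bmod p^n$ lies in the subgroup $A(F^s)/p^n$ of $A(E_\infty^s)/p^n$, for all $g$ and $n$. An element of $\Gal_E$ lifting $\rec(t)$ sends it to $mx(t^\infty g)\bmod p^n$.
\end{proposition}
\begin{proof}
We rescale by uniform integers without comment. Restrict $\widehat c_{\ell,n}$ to $\St_\infty$ in the factor at $\infty$. By Lemmas \ref{lem:uniq} and \ref{lem:harm} this gives a map
\[
f\colon\otimes_{\p\in S'}\fE_{\ell_\p}\longrightarrow\varinjlim Y_K/p^n
\]
that does not depend on $\ell_\infty$. (If $S'=\emptyset$, it is a multiple of $c\in Y_K$.)

By (U2), $Y_K/p^n$ is the character group of the connected part $J_K[p^n]^0$, which is defined over $F$. So $\Gal_F$ acts on the target of $f$, commuting with $G_{S'}$ and the Hecke operators. By (U3) it acts on $f(\St_{S'})$ through $\rho$. Lemma \ref{lem:uniq}, applied to $\gamma f-\rho(\gamma)f$, shows that it acts through $\rho$ on the whole image.

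Let $v=\otimes_{\p\in S'}v_{\ell_\p}$ and $\varphi=f(v)$. Choose $K$ fixing $v$ with $\varphi\in Y_K/p^n$. We have just shown that $\varphi$ defines an $F$-homomorphism $h^0\colon J_K[p^n]^0\to A[p^n]^0$. The obstruction to extending it to a homomorphism
\[
h\colon J_K[p^n]\longrightarrow A[p^n]
\]
lies in $\HH^1_{\rm fl}(F,A[p^n]\otimes M)$, where $M$ is dual to the \'etale quotient of $J_K[p^n]$. By (U2), its localization at $\infty$ is given by the periods of $\varphi$ in $A(E_\infty)/p^n$. Every $\ell_\infty\in W_\infty$ kills these periods, because $\widehat c_{\ell,n}(\cdot\otimes v)$ extends $\varphi$ to $\fE_{\ell_\infty}$. So the obstruction vanishes at $\infty$. By \eqref{eq:flat} and Lemma \ref{lem:inj} it vanishes globally, and $h$ exists over $F$.

Composing $h$ with the Kummer map gives a Galois equivariant map $J_K(F^s)\to A(F^s)/p^n$. The divisor $D=\theta[\tau,g]$ has degree zero on each component of $X_K$. Its Kummer class over $E_\infty$ comes from $J_K[p^n]^0$. So its image under $h$ is the multiplicative integral attached to $\varphi$ and $D$ in (U2). Applying $\ell_\infty$ to this integral gives the value of $\widehat c_{\ell,n}(v_{\ell_\infty}\otimes v)$ on $D$, which is a uniform multiple of $\Phi_\ell(g)$. Hence $h$ sends $D$ to $mx(g)\bmod p^n$, and (U4) concludes the proof.
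\end{proof}

\section{Selmer complexes}
Let $\Sigma$ be a finite set of places of $E$, each of which either lies in $S$, or is good ordinary and prime to $\cc$. Let $\Gamma_\Sigma$ be the Galois group of the compositum of all $\Z_p$-extensions of $E$ unramified outside $\Sigma$. Put $\Lambda_\Sigma=\OO[[\Gamma_\Sigma]]$. We view its elements as functions of the character $\psi=\chi\xi$, where $\xi\colon\Gamma_\Sigma\to\Qb_p^\times$ is continuous.

\subsection{Construction}
For each place $v$ we define a group $D_v$ and a flat $\OO$-module $A_v^+$ mapping to $A(E_v^s)\otimes\OO(\chi)$:
\begin{itemize}
\item if $v\notin\Sigma$, then $D_v=\Gal_v/I_v$ and $A_v^+=(A(E_v^s)\otimes\OO(\chi))^{I_v}$;
\item if $v\in\Sigma\cap S$, then $D_v=\Gal_v$ and $A_v^+=(E_v^s)^\times\otimes\OO$;
\item if $v\in\Sigma\setminus S$, then $D_v=\Gal_v$ and $A_v^+=A_1(E_v^s)\otimes\OO(\chi)$, where $A_1$ is the kernel of reduction.
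\end{itemize}
Let $M$ be a finite discrete $\Lambda_\Sigma$-module, on which $\Gal_E$ acts through $\Gamma_\Sigma$. We define $\sC_\Sigma(M)$ as the cone, shifted by $[-2]$, of the map of cochain complexes
\begin{multline*}
C^\bullet(\Gal_E,A(F^s)\otimes M(\chi))\oplus\prod_vC^\bullet(D_v,A_v^+\otimes_\OO M)\\
\longrightarrow{\prod_v}'C^\bullet(\Gal_v,A(E_v^s)\otimes M(\chi)).
\end{multline*}
The last product is restricted with respect to the local conditions. The cohomology $\HH^i_\Sigma(M)$ lives in degrees one and two, and fits in an exact sequence
\begin{multline}\label{eq:les}
0\to\HH^1_\Sigma(M)\to\cH(M(\chi))\oplus\prod_v\HH^0(D_v,A_v^+\otimes M)\to\cP(M(\chi))\\
\to\HH^2_\Sigma(M)\to\prod_v\HH^1(D_v,A_v^+\otimes M)\to0.
\end{multline}

The local terms are familiar. For $v\notin\Sigma$ they come from the N\'eron model of the abelian variety $A\otimes\Z[\chi]$. The group $\HH^0$ injects into $\cH_v$. By Lang's theorem $\HH^1$ is finite and killed by the order of the component group.

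For $v\in\Sigma$ they are the flat cohomology groups of $A[p^n]^0\otimes M(\chi)$. The map $A_v^+\otimes M\to A(E^s_v)\otimes M(\chi)$ is onto with kernel $M(\rho\chi)$, and $\HH^1$ is $M(\rho^{-1}\chi)_{\Gal_v}$. In particular there are functorial maps
\begin{equation}\label{eq:maps}
R\Gamma(\Gal_v,M(\rho\chi))[-1]\xrightarrow{\ i_v\ }\sC_\Sigma(M)\longrightarrow R\Gamma(\Gal_v,A_v^+\otimes M)[-1].
\end{equation}

In all cases $\HH^0$ has compact open image in $\cH_v$. By local duality, the images for $M(\chi)$ and for its dual are exact annihilators of each other, up to groups of bounded exponent at the finitely many bad places outside $\Sigma$. Let $\Sel(\psi)$ be the image of $\HH^1_\Sigma(\psi)$ in $\cH(\psi)$; for $\psi=\chi$ it is the space of the introduction. Then \eqref{eq:les} and global duality give exact sequences
\begin{equation}\label{eq:sel}
\begin{aligned}
0\to\bigoplus_{v\in\Sigma,\ \rho\psi|_{\Gal_v}=1}\Qb_p\kappa_v&\to\HH^1_\Sigma(\psi)\to\Sel(\psi)\to0,\\
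0\to\bigoplus_{v\in\Sigma,\ \rho^{-1}\psi|_{\Gal_v}=1}\Qb_p\inv_v&\to\HH^2_\Sigma(\psi)^\vee\to\Sel(\psi^{-1})\to0.
\end{aligned}
\end{equation}
Here $\kappa_v=i_v(1)$, the functional $\inv_v$ is induced by the second map of \eqref{eq:maps}, and $\vee$ is the linear dual.

\begin{lemma}
There is a matrix $\bM_\Sigma$ over $\Lambda_\Sigma$ such that $\sC_\Sigma(M)$ is functorially quasi-isomorphic to the complex $\bM_\Sigma\colon M^a\to M^b$ in degrees one and two.
\end{lemma}
\begin{proof}
The terms of $\sC_\Sigma(M)$ are exact in $M$. So for a finite quotient $R$ of $\Lambda_\Sigma$, the complex $\sC_\Sigma(R)$ consists of flat, hence free, $R$-modules, and $\sC_\Sigma(M)=\sC_\Sigma(R)\otimes_RM$. Such a complex is the sum of a minimal complex and a contractible one, and these splittings lift along surjections of finite local rings. The ranks of the minimal complex are the dimensions of the $\HH^i_\Sigma(\OO/\varpi)$. They are finite by \eqref{eq:les}, since $\cH$ is discrete and cocompact in $\cP$.
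\end{proof}

\subsection{Changing the local conditions}
Let $\alpha_v\in\Z_p^\times$ be the unit root of Frobenius at a good ordinary place, and put $\alpha_\p=1$ for $\p\in S$. For $\psi$ unramified at $v$ we set
\begin{equation}\label{eq:euler}
e_v(\psi)=\begin{cases}1-\psi(\varpi_v)^{-1}&\text{if }v\in S,\\ (1-\alpha_v^{-1}\psi(\varpi_v))(1-\alpha_v^{-1}\psi(\varpi_v)^{-1})&\text{otherwise.}\end{cases}
\end{equation}
Let $\Sigma_1=\Sigma\sqcup\{v\}$ and let $M$ be a $\Lambda_\Sigma$-module. Define an intermediate complex $\sC^u(M)$ by taking $D_v=\Gal_v/I_v$, acting on the units of $E_v^{\rm ur}$ if $v\in S$ and on $A_1(E_v^{\rm ur})$ otherwise.

\begin{lemma}\label{lem:change}
There is an exact triangle
\[
\sC^u(M)\to\sC_{\Sigma_1}(M)\to R\Gamma(\Gal_v/I_v,M(\rho^{-1}\chi))[-1].
\]
If $v\in S$, the cone of $\sC^u(M)\to\sC_\Sigma(M)$ has cohomology of bounded exponent. Otherwise there is an exact triangle
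\[
R\Gamma(\Gal_v/I_v,M(\rho\chi))[-1]\to\sC^u(M)\to\sC_\Sigma(M).
\]
\end{lemma}
\begin{proof}
Over $E_v^{\rm ur}$, the flat cohomology of $\mu_{p^n}$ is $(E_v^{\rm ur})^\times/p^n$ in degree one. The valuation map, twisted by $\rho^{-1}\chi$, gives the first triangle. For the other claims, note that the quotient of $A(E_v^{\rm ur})$ by the intermediate subgroup is finite if $v\in S$. Otherwise it is $p$-divisible with Tate module $\Z_p(\rho)$.
\end{proof}

The next result is a version of the $\chi$-formula of (\cite{TTT}, Theorem 1).

\begin{proposition}\label{prop:line}
The matrix $\bM_\Sigma$ is square. Let $\psi$ have finite order and put $\psi_z=\psi\cdot(1+z)^{\deg}$. On the disc $|z|<1$, the functions
\[
\det\bM_\Sigma(\psi_z)\qquad\text{and}\qquad L(A/E,\psi_z,1)\prod_{v\in\Sigma,\ \psi|_{I_v}=1}e_v(\psi_z)
\]
have the same zeros, counted with multiplicity.
\end{proposition}
\begin{proof}
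Let $H/E$ be cut out by $\psi$. If $\psi$ is unramified at $v\in\Sigma$, Lemma \ref{lem:change} removes $v$ from $\Sigma$ at the cost of the factor $e_v$. If $\psi$ is ramified at $v$, apply that lemma over $H$. The group $I_v$ acts trivially on the extra terms, so their $\psi$-parts have bounded exponent. By restriction and corestriction, passing to the local condition $(A(E_v^s)\otimes\OO(\psi))^{I_v}$ changes nothing after inverting $p$. We may thus take $\Sigma=\emptyset$, with $\psi$ in the role of $\chi$.

Let $\F_\infty/\F$ be the $\Z_p$-extension. By \eqref{eq:les} and Shapiro's lemma, the cokernel $X$ of the transpose of $\bM_\emptyset$ is, up to bounded exponent, dual to the $\psi$-part of $\Sel_{p^\infty}(A/H\otimes_\F\F_\infty)$.

Let $\mathscr X_{/\F}$ be the minimal regular surface with generic fibre $A_{/H}$. Its Brauer group is the Tate--Shafarevich group (\cite{Gro}, Section 4). Hence the rational Tate module of $\Sel_{p^\infty}(A/H\otimes_\F\overline\F)$ is the quotient of $\HH^2_{\rm fl}(\mathscr X_{\overline\F},\Q_p(1))$ by the classes of the zero section and of the fibre components. This flat cohomology group is a $\Q_p$-form of the slope one part of $\HH^2_{\rm cris}$ (\cite{Ill}, II.5.5). For $\delta\in\Gal(H/E)$, the traces of $\delta\Frob^k$ on crystalline and $l$-adic cohomology agree \cite{KM}. The corresponding quotient of $l$-adic cohomology computes the $L$-function.

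It follows that $X$ is torsion, and that its characteristic series has the same zeros as $L(A/E,\psi_z,1)$ in $|z|<1$. (By the functional equation, inverting $\psi_z$ does not change these zeros.) At a general finite order point $\psi_z$ both Selmer groups in \eqref{eq:sel} vanish, so the matrix is square.
\end{proof}

We put $\sF_\Sigma=\det\bM_\Sigma$. By Lemma \ref{lem:change}, if $v$ is good ordinary then
\begin{equation}\label{eq:Fres}
\sF_{\Sigma\sqcup\{v\}}|_{\Gamma_\Sigma}=\text{unit}\cdot e_v\cdot\sF_\Sigma.
\end{equation}

\subsection{Bockstein maps}
For $\lambda\in\Hom(\Gamma_\Sigma,\Z_p)\otimes\Qb_p$, the derivative of $\bM_\Sigma$ along $\psi e^{x\lambda}$ induces a map
\[
\beta_\lambda\colon\HH^1_\Sigma(\psi)\longrightarrow\HH^2_\Sigma(\psi).
\]
It is the boundary map of this first order deformation, so it commutes up to sign with \eqref{eq:maps}. On the outer terms of \eqref{eq:maps} the boundary map is the cup product with the local component $\lambda_v$. In particular
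\begin{equation}\label{eq:kappa}
\beta_\lambda(\kappa_v)=\pm i_v(\lambda_v).
\end{equation}
Up to sign, the map $\cH_v(\psi)\to\HH^2_\Sigma(\psi)$ of \eqref{eq:les} is the projection to $\HH^1(\Gal_v,\rho\psi)$ followed by $i_v$.

\begin{lemma}\label{lem:bock}
Suppose that $S\subseteq\Sigma$, that $\psi$ is trivial at the places of $S$, and that $\rho^{\pm1}\psi$ are non-trivial at the other places of $\Sigma$. Let $(y_i)$ and $(y_i')$ be bases of $\Sel(\psi)$ and $\Sel(\psi^{-1})$, and compute $\det\beta_\lambda$ in the bases given by \eqref{eq:sel}.
\begin{enumerate}
\item[(a)] If $\dim\Sel(\psi)=r$ and $\lambda_\p(q_\p)=0$ for all $\p\in S$, then
\[
\det\beta_\lambda=\pm\det(\lambda_\p(y_i))\cdot\det(\lambda_\p(y_i')).
\]
\item[(b)] If $\psi=\chi$ and the two bases lie in $A(E_\cc)^{\chi^{\pm1}}$, then
\[
\det\beta_{\deg}=\pm\prod_{\p\in S}\deg(q_\p)\cdot\det\big(\langle y_i,y_j'\rangle/\log|\F|\big).
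\]
\end{enumerate}
\end{lemma}
\begin{proof}
A class $y\in\HH^1_\Sigma(\psi)$ has a component $\tilde y_\p$ in the completion of $E_\p^\times$. By local class field theory, $\inv_\p(\beta_\lambda y)=\pm\lambda_\p(\tilde y_\p)$. For $y=\kappa_{\p'}$ this component is $q_\p^{\pm1}$ if $\p=\p'$ and trivial otherwise.

If $\lambda_\p(q_\p)=0$, then $\lambda_\p$ lifts to $\cH_\p(\psi)$, and the Tate pairing of the lift with a local point $y'$ is $\pm\lambda_\p(y')$. So $y'(\beta_\lambda\kappa_\p)=\pm\lambda_\p(y')$ by \eqref{eq:kappa}. In case (a), the matrix of $\beta_\lambda$ therefore has a zero $r\times r$ block, and its two off-diagonal blocks are the matrices in the statement.

For (b), use the intermediate condition at all places of $\Sigma$. By Lemma \ref{lem:change}, the resulting complex is quasi-isomorphic to $\sC_\emptyset$ near $\chi$. Its $\HH^1$ is a complement of the $\kappa_\p$, and its $\HH^2$ is the common kernel of the $\inv_\p$. So $\beta_{\deg}$ is block triangular, and it remains to see that on $\sC_\emptyset$
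\[
y'(\beta_{\deg}y)=\pm\langle y,y'\rangle/\log|\F|.
\]
This is classical (cf.\ \cite{Sch}, \cite{KT}), and we recall the reason. After restricting to $E_\cc$ and taking multiples, we may assume that $\chi=1$ and that $y$ is a section of the connected N\'eron model. The point $y'$ defines an extension of this model by $\mathbb G_m$. It gives a boundary map to the analogous complex for $\mathbb G_m$, which commutes with Bockstein maps up to sign. On $\HH^2$ this map is the functional $y'$. On $\HH^1$ it sends $y$ to the pull-back of the Poincar\'e bundle along $(y,y')$, whose degree is $\pm\langle y,y'\rangle/\log|\F|$. Finally, the Bockstein map for $\mathbb G_m$ is the degree, by local class field theory.
\end{proof}

\subsection{The \'etale quotient}
As $j(A)$ is not constant, $A$ has potentially supersingular reduction at some place $v_{\rm ss}$. This place is never in $\Sigma$.

\begin{lemma}\label{lem:etale}
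The map $\Sel(\psi)\to\HH^1(\Gal_E,\rho\psi)$ induced by the \'etale quotient of $A[p^\infty]$ is injective.
\end{lemma}
\begin{proof}
Choose a finite separable extension $F'$ of the completion of $E^{\rm ur}_{v_{\rm ss}}$ over which $A$ has good reduction and $\psi$ is trivial. A multiple of $y\in\Sel(\psi)$ restricts to an element of $\varprojlim A(F')\otimes\OO/p^n=A_1(F')\otimes_{\Z_p}\OO$. If the \'etale image of $y$ vanishes, then a further multiple lies in the image of every iterate of the Verschiebung. The reduction is supersingular, so the Verschiebung strictly increases valuations on the formal group. Hence the restriction vanishes, and $y=0$ by Lemma \ref{lem:inj}.
\end{proof}

\section{p-adic L-functions}
\subsection{Construction}\label{sec:Lp}
We recall the usual construction (\cite{MTT}; \cite{Tan93}, \cite{Tan26} for function fields). Consider a bounded automorphic function $\Phi$ that is a newvector for $A$ at an ordinary place $v$, and a torus which is diagonal at $v$. Let $\Phi^\alpha$ be the stabilization of $\Phi$ whose Kirillov function is $\alpha_v^{\ord x}|x|$ on $\OO_v$. It has $U_v$-eigenvalue $\alpha_v$. Hence the functions
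\begin{equation}\label{eq:meas}
t\longmapsto\alpha_v^{-k}\,\Phi^\alpha\Big(t\begin{pmatrix}\varpi_v^k&1\\0&1\end{pmatrix}\Big),\qquad k\ge1,
\end{equation}
on the torus modulo $1+\varpi_v^k\OO_v$ satisfy the distribution relation, and define a bounded measure.

Integrating a finite order character $\psi$ against this measure gives a toric period. Its local zeta integral is $\int\Psi_v(x)\alpha_v^{\ord x}\psi_v(x)\,dx$, where $\Psi_v$ is an additive character of conductor $\OO_v$. This integral is the local $L$-factor times $e_v(\psi)$. Here $e_v$ is given by \eqref{eq:euler} if $\psi_v$ is unramified, and by
\[
e_v(\psi)=\alpha_v^{-k}\sum_{u\in(\OO_v/\varpi_v^k)^\times}\psi_v(u\varpi_v^{-k})\Psi_v(u\varpi_v^{-k})
\]
if $\psi_v$ has conductor $k\geq1$. We take $\Psi_\p$ trivial on $F_\p$ for $\p\in S$, and we take the same additive character at conjugate split places.

Apply this at all $v\in\Sigma$ to the cusp form of $A_{/E}$ on $\mathrm{PGL}_2(\A_E)$ and to the split torus. Outside $\Sigma$, use fixed vectors whose zeta integrals against the unramified twists of $\chi_v$ are the local $L$-factors. We obtain an element $\sL_\Sigma\in\Lambda_\Sigma[1/p]$ such that, for all $\psi$ of finite order,
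\begin{equation}\label{eq:interp}
\sL_\Sigma(\psi)=L(A/E,\psi,1)\prod_{v\in\Sigma}e_v(\psi).
\end{equation}
By density this formula also holds for the characters $\psi_z$.

\subsection{Comparison with the Selmer complex}
From now on $S\subseteq\Sigma$. The letter $\Gamma$ denotes a quotient $\Z_p^d$ of $\Gamma_\Sigma$ that is ramified at every place of $\Sigma$ and through which $\deg$ factors. Thus $d\ge2$. We write $\sL$ and $\sF$ for the images of $\sL_\Sigma$ and $\sF_\Sigma$ in $\Lambda[1/p]$, where $\Lambda=\OO[[\Gamma]]$.

\begin{theorem}\label{thm:div}
We have $\sL=u\cdot\sF$ with $u\in\Lambda[1/p]$ and $u(\chi)\neq0$.
\end{theorem}

By Proposition \ref{prop:line}, $\sL/\sF$ is a unit on each disc $\{\psi_z\}$ with $\psi$ of finite order. So it suffices to show that $\sL/\sF$ has no poles. The difficulty is that a divisor may miss almost all of these discs.

Call an irreducible $f\in\Lambda$, prime to $\varpi$, a \emph{pole} if it divides the denominator of $\sL/\sF$. Let $V(f)$ be its zero locus in the generic fibre.

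\begin{lemma}\label{lem:pole}
Let $f$ be a pole. Let $\Gamma_0$ be a free quotient of $\Gamma$ of rank at least two, through which $\deg$ factors and which is unramified at a good ordinary place $v\nmid\cc$. If $f|_{\Gamma_0}$ is non-zero modulo $\varpi$, then it is prime to $e_v$.
\end{lemma}
\begin{proof}
Write $\Gamma=\Gamma'\times\Z_p$ with $\Gamma'=\ker(\deg)$. For $a\colon\Gamma'\to\Z_p$, let $f_a(x,z)$ be the restriction of $f$ to the characters $\chi(1+x)^a(1+z)^{\deg}$. Write $\sum c_i(x)z^i$ for its reduction modulo $\varpi$.

Modulo $\varpi$, a non-zero series is divisible by only finitely many of the primes $[\gamma]-1$ with $\gamma$ primitive. Cutting down one variable at a time, we find $a\neq0$ factoring through $\Gamma_0$ with $f_a\not\equiv0$. Suppose that $f|_{\Gamma_0}$ shares a factor with $e_v$. As $e_v\not\equiv0$ modulo $(\varpi,x)$, the reduction of $f_a$ is not a unit times a power of $x$. Thus
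\begin{equation}\label{eq:newton}
\ord_xc_i<\ord_xc_0\quad\text{for some }i.
\end{equation}
This is an open condition on $a$.

Let $h$ be the numerator of $\sL/\sF$ in lowest terms, so that $V(f,h)$ has codimension at least two. It contains no disc $\{\psi_z\}$ with $\psi$ of finite order, because $f\mid\sF$. So the $\gamma\in\Gamma'$ with $[\gamma]=1$ on a given positive-dimensional component form a subgroup of infinite index. We again cut down one variable at a time, using $\gamma$ close to $\ker a$ and outside these subgroups. In this way we move $a$ slightly, preserving \eqref{eq:newton}, so that $f_a$ and $h_a$ have only finitely many common zeros.

By \eqref{eq:newton} and the Newton polygon, $f_a(\zeta-1,z)$ has a zero in $|z|<1$ for every root of unity $\zeta$ of large $p$-power order. The function $h_a$ vanishes there too, since $\sL/\sF$ is a unit on this disc. This is a contradiction.
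\end{proof}

For $w\in\Sigma$ the image of $\Gal_w$ in $\Gamma$ has rank at least two. So the condition
\begin{equation}\label{eq:gen}
\rho\psi\text{ and }\rho^{-1}\psi\text{ are non-trivial on }\Gal_w\text{ for all }w\in\Sigma
\end{equation}
holds outside a closed subset of codimension two.

\begin{lemma}\label{lem:cheb}
Let $f$ be a pole and $U\subseteq V(f)$ a dense Zariski open subset. There are a good ordinary place $v\notin\Sigma$ prime to $\cc$ and a point $\psi_1\in U$ such that $\rho\psi_1$ is trivial on $\Gal_v$ and the map
\[
\HH^1_\Sigma(\psi_1)\longrightarrow\HH^1(\Gal_v/I_v,\rho\psi_1)=\Qb_p
\]
induced by the \'etale quotient is onto.
\end{lemma}
\begin{proof}
Choose a non-zero vector in the kernel of $\bM_\Sigma$ over $\Lambda/f$. Represent its \'etale image by a continuous cocycle $Y\colon\Gal_E\to\Lambda/f$. Shrink $U$ so that it is smooth, \eqref{eq:gen} holds on it, and the vector does not vanish on it. By \eqref{eq:sel} and Lemma \ref{lem:etale}, no specialization $Y_\psi$ with $\psi\in U$ is a coboundary.

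Choose $\gamma\in\ker\chi$ such that $\rho(\gamma)\equiv1\pmod p$ and $[\gamma]-1$ is prime to $f$ modulo $\varpi$. Then $(\varpi,f,a[\gamma]-1)$ is a regular sequence for every $a\in1+p\Z_p$. So the equations $a\psi(\gamma)=1$ define non-empty, pairwise disjoint divisors of $V(f)$, and almost all of them meet $U$.

By Igusa's theorem \cite{Igu}, $\rho$ has infinite image on the inertia group at $v_{\rm ss}$, whereas $\Gamma$ is unramified there. Multiplying $\gamma$ by an element of this inertia group, we therefore find $\psi_0\in U$ with $\rho\psi_0(\gamma)=1$.

As $\rho\psi_0\neq1$ and $Y_{\psi_0}$ is not a coboundary, $Y_{\psi_0}$ is non-zero on some commutator. Multiplying $\gamma$ by this commutator if necessary, we also get $Y_{\psi_0}(\gamma)\ne0$.

Take a small closed one-dimensional disc in $U$ through $\psi_0$ on which $\rho\psi(\gamma)$ is not constant. By Chebotarev's theorem, there are Frobenius elements at which $\rho\psi$ and $Y$ approximate their values at $\gamma$ uniformly on this disc. By continuity of roots, $\rho\psi(\Frob_v)-1$ then has a zero $\psi_1$ as close to $\psi_0$ as we wish. For a good enough approximation, $Y_{\psi_1}(\Frob_v)\ne0$.
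\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:div}]
Suppose that a pole exists for some pair $(\Sigma,\Gamma)$. To a pole $f$ we attach three integers: the exponent $\mu$ of $\varpi$ in $\sF$, the exponent $m$ of $f$ in $\sF$, and the generic corank $k\geq1$ of $\bM_\Sigma$ on $V(f)$. Choose $(\Sigma,\Gamma,f)$ so that $(\mu,m,k)$ is lexicographically minimal.

Let $U\subseteq V(f)$ be the open set where $df\ne0$, $\sF/f^m\neq0$, the corank is $k$, and \eqref{eq:gen} holds. Take $v$ and $\psi_1$ from Lemma \ref{lem:cheb} and put $\Sigma_1=\Sigma\cup\{v\}$. Since $\alpha_v^2\neq1$, the character $\rho^{-1}\psi_1$ is non-trivial on $\Gal_v$. So Lemma \ref{lem:change} gives an exact sequence
\begin{multline*}
0\to\Qb_p\kappa_v\to\HH^1_{\Sigma_1}(\psi_1)\to\HH^1_\Sigma(\psi_1)\twoheadrightarrow\HH^1(\Gal_v/I_v,\Qb_p)\\
\xrightarrow{\ i_v\ }\HH^2_{\Sigma_1}(\psi_1)\to\HH^2_\Sigma(\psi_1)\to0.
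\end{multline*}
Hence $\bM_{\Sigma_1}$ has corank $k$ at $\psi_1$, and $i_v$ kills the unramified homomorphisms.

However, $i_v$ is not zero on $\HH^1(\Gal_v,\Qb_p)$. Indeed, by \eqref{eq:sel} a non-zero functional on $\HH^2_{\Sigma_1}(\psi_1)$ is a non-zero class in $\Sel(\psi_1^{-1})$. By Lemma \ref{lem:inj} this class pairs non-trivially with $\cH_v(\psi_1)$. Every continuous homomorphism $\OO_v^\times\to\Z_p$ has a multiple that extends to $\Gamma_{\{v\}}$. So there is $\lambda\colon\Gamma_{\{v\}}\to\Z_p$ with $i_v(\lambda_v)\ne0$. By \eqref{eq:kappa},
\begin{equation}\label{eq:contra}
\beta_{\lambda+\lambda_0}\neq0\quad\text{at }\psi_1,\quad\text{for all }\lambda_0\in\Hom(\Gamma,\Qb_p).
\end{equation}

Let $\Gamma_1$ be the image of $\Gamma_{\Sigma_1}$ in $\Gamma\times\Z_p$, the second coordinate being $\lambda$. Write $\sL_1,\sF_1$ for the corresponding functions. By \eqref{eq:Fres} and \eqref{eq:interp}, they restrict to $e_v\sL$ and $e_v\sF$ up to units. So there is a pole $f_1$ for $(\Sigma_1,\Gamma_1)$ such that $f$ divides $f_1|_\Gamma$. We compare its invariants $(\mu_1,m_1,k_1)$ with those of $f$.
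\begin{itemize}
\item As $\varpi\nmid e_v$, we have $\mu_1\le\mu$. By minimality $\mu_1=\mu$, and so $f_1|_\Gamma$ is non-zero modulo $\varpi$.
\item By Lemma \ref{lem:pole}, $f_1|_\Gamma$ is prime to $e_v$, so its $m_1$-th power divides $\sF$. By minimality $m_1=m$, and $f_1|_\Gamma$ is $f$ times a divisor of $\sF/f^m$. Hence $d(f_1|_\Gamma)\ne0$ at $\psi_1$. Thus $V(f_1)$ is smooth at $\psi_1$, and has a tangent vector of the form $\lambda+\lambda_0$.
\item By semicontinuity $k_1\le k$, and by minimality $k_1=k$.
\end{itemize}
So $\bM_{\Sigma_1}$ has constant rank on the smooth hypersurface $V(f_1)$ near $\psi_1$. Its Bockstein maps therefore vanish in all directions tangent to $V(f_1)$. This contradicts \eqref{eq:contra}.
\end{proof}

\section{The Gross--Zagier formula}
Fix a good ordinary place $\q$ of $F$, prime to $\cc$ and to the level of $\phi^S$, which splits as $\mathfrak Q\overline{\mathfrak Q}$ in $E$ and at which $E_\q\to B_\q$ is the standard diagonal embedding. Put $\Sigma=S\cup\{\mathfrak Q,\overline{\mathfrak Q}\}$. In this section all characters $\psi=\chi\xi$ are anticyclotomic.

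\subsection{Anticyclotomic p-adic L-functions}
Write $\int^\alpha\psi\Phi$ for the integral of $\psi$ over $[T]$ against the measure \eqref{eq:meas} at $\q$. Viewing $\psi_\p$ as a function on $\mathbb P^1(F_\p)=T_\p$, we define
\[
\Theta(\psi)=\int^\alpha\psi\cdot c(\otimes_{\p\in S}\psi_\p).
\]
The integrand is invariant under $T_S$, and $\Theta$ lies in the anticyclotomic Iwasawa algebra with $p$ inverted. For $\psi$ trivial on $T_S$ we also define $\PP^\psi_\q\in\widehat A(E_S)$ by
\[
\PP_\q^\psi(\ell)=\int^\alpha\psi\,\Phi_\ell.
\]
This number is continuous in $\psi$, and $\PP_\q^{\chi^{\pm1}}=e\cdot\PP_A^{\chi^{\pm1}}$ with $e=e_{\mathfrak Q}(\chi)=e_{\overline{\mathfrak Q}}(\chi)\neq0$. Modulo $p^n$ the integral is a finite sum, so $\PP_\q^\psi$ is $\psi$-global by Proposition \ref{prop:global}.

\begin{proposition}\label{prop:wald}
There is an Iwasawa function $C$ with $C(\chi)=C^0_\chi$ such that
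\[
\Theta(\psi)\Theta(\psi^{-1})=C(\psi)\sL_\Sigma(\psi).
\]
\end{proposition}
\begin{proof}
By density we may assume that $\psi$ has finite order and is ramified at all places of $\Sigma$. We compare the local factors of \eqref{eq:W} with those of \eqref{eq:interp}.

Let $\p\in S$ and $N=N\p$, and let $k$ be the conductor of $\psi_\p$. For $i\ge1$, the ball of radius $N^{-i}$ around $1\in T_\p$ is a subgroup of volume $N^{1-i}/(N+1)$. Hence
\[
(\psi_\p,\psi_\p^{-1})_\p=\int_{T_\p}\frac{1-\psi_\p(t)}{d(t,1)^2}\,dt=1+\sum_{i=1}^{k-1}\frac{(N^{2i}-N^{2i-2})N^{1-i}}{N+1}=N^{k-1}.
\]
We have $L(1,\eta_\p)=N/(N+1)$ and $L(1,\pi_\p,\mathrm{ad})=\zeta_\p(2)$, so $\sI_\p=N^k/(N+1)$. On the other side, summing the Gauss sum over cosets of $\OO_{F_\p}^\times$ gives $e_\p(\psi)=N^k$.

At $\q$, the integral $\sI_\q$ is a product of two normalized zeta integrals in the Kirillov model. So it equals its spherical value times $e_{\mathfrak Q}(\psi)e_{\overline{\mathfrak Q}}(\psi)$. At the remaining non-split places $\xi_v$ is trivial. At the remaining split places $\sI_v$ is a Laurent polynomial in $\xi(\varpi_v)$, equal to $1$ for almost all $v$.
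\end{proof}

The map $T_S\to T(F)\backslash T(\A)/\prod_{v\notin S}\OO_{E_v}^\times$ has finite kernel and cokernel. So every $\ell\in W^-$ is the tuple of components at $S$ of an anticyclotomic $\lambda\colon\Gamma_S\to\Q_p$.

Let $\psi$ be trivial on $T_S$. Constants vanish in $\St_\p$, so \eqref{eq:split} gives
\[
\Theta(\psi e^{x\lambda})=x^r\PP_\q^\psi(\ell)+O(x^{r+1}).
\]
This is the analogue of (\cite{FG}, Theorem A). Together with Proposition \ref{prop:wald} it yields
\begin{equation}\label{eq:taylor}
C(\psi)\sL_\Sigma(\psi e^{x\lambda})=(-1)^r\,\PP_\q^\psi(\ell)\,\PP_\q^{\psi^{-1}}(\ell)\,x^{2r}+O(x^{2r+1})
\end{equation}
whenever $C(\psi)\ne0$.

\subsection{Characters of constant Selmer rank}
Put $k=r+r_{\rm sel}$. By \eqref{eq:sel}, this is the corank of $\bM_\Sigma$ at $\chi$. The group $1+\q\OO_\q$ has infinite $\Z_p$-rank, so there is an anticyclotomic $\Z_p^d$-extension unramified outside $\q$ with $d>k^2$. Its characters are trivial on $T_S$.

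In the corresponding family of twists of $\chi$, let $Z$ be the locus where $\bM_\Sigma$ has corank $k$. Near $\chi$ it is cut out by $k^2$ equations, so it has positive dimension at $\chi$. Hence \emph{$\chi$ is a $p$-adic limit of points $\psi\in Z$ with $\psi^2\neq1$}.

Shrink $Z$ around $\chi$. Then $C$ does not vanish on $Z$, Lemma \ref{lem:bock} applies at each of its points, and the kernel and cokernel of $\bM_\Sigma$ are free over $Z$. So any bases of $\Sel(\chi)$ and $\Sel(\chi^{-1})$ spread out to bases $(y_i)$ of $\Sel(\psi)$ and $(y_i')$ of $\Sel(\psi^{-1})$. Put
\[
R_\psi=\det(y_1\wedge\dots\wedge y_r),\qquad R'_\psi=\det(y'_1\wedge\dots\wedge y'_r)\qquad\text{if }r_{\rm sel}=r.
\]
For $\ell_\p\in W_\p$, the numbers $\ell_\p(y_i)$ and $\ell_\p(y'_i)=\pm y_i'(i_\p(\ell_\p))$ are regular functions on $Z$, because the maps \eqref{eq:maps} are functorial in $M$.

By Theorem \ref{thm:div}, there is a regular function $\nu$ on $Z$, non-zero near $\chi$, such that
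\begin{equation}\label{eq:lead}
\sL_\Sigma(\psi e^{x\lambda})=\nu(\psi)\det(\beta_\lambda)\,x^k+O(x^{k+1})
\end{equation}
for all $\lambda$. It does not depend on $\lambda$, since the elements $u$ for different $\Gamma$ are compatible.

\begin{theorem}\label{thm:B}
If $r_{\rm sel}>r$, then $\PP^\chi_A=0$. If $r_{\rm sel}=r$, then $\PP_A^\chi$ is a basis of the line $\det(\wedge^r\Sel(\chi))$, and
\begin{equation}\label{eq:tensor}
e^2\cdot\PP_A^\chi\otimes\PP_A^{\chi^{-1}}=\pm C^0_\chi\,\nu(\chi)\cdot R_\chi\otimes R'_\chi.
\end{equation}
\end{theorem}
\begin{proof}
Let $\psi\in Z$ be close to $\chi$, with $\psi^2\neq1$. We regard multilinear forms as polynomial functions on finitely generated submodules of $W^-$.

Suppose $r_{\rm sel}>r$. Then $k>2r$, so by \eqref{eq:taylor} and \eqref{eq:lead} the product $\PP_\q^\psi\cdot\PP_\q^{\psi^{-1}}$ vanishes on $W^-$. One of the factors vanishes on $W^-$, and hence everywhere by Lemma \ref{lem:minus}. Letting $\psi$ tend to $\chi$ gives $\PP_A^\chi\otimes\PP_A^{\chi^{-1}}=0$. By Lemma \ref{lem:conj} both factors are zero.

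Suppose $r_{\rm sel}=r$. The same two formulas and Lemma \ref{lem:bock}(a) give
\[
\PP_\q^\psi\cdot\PP_\q^{\psi^{-1}}=\pm C(\psi)\nu(\psi)\cdot R_\psi\cdot R'_\psi\qquad\text{on }W^-.
\]
By Lemma \ref{lem:minus}, the $r^2$ linear forms $\ell_\p(y_i)$ on $W^-$ are independent. So $R_\psi$ is a generic determinant, and in particular it is irreducible. Conjugation exchanges $\Sel(\psi)$ and $\Sel(\psi^{-1})$, so $R'_\psi$ is proportional to $R_\psi$ on $W^-$. By unique factorization,
\[
\PP_\q^\psi=bR_\psi,\qquad\PP_\q^{\psi^{-1}}=b'R'_\psi,\qquad bb'=\pm C(\psi)\nu(\psi)
\]
on $W^-$, for some scalars $b,b'$.

Both sides of the first equality are $\psi$-global, and both sides of the second are $\psi^{-1}$-global. By Lemma \ref{lem:minus} the equalities hold on all of $W$. Therefore
\[
\PP_\q^\psi(\ell)\,\PP_\q^{\psi^{-1}}(\ell')=\pm C(\psi)\nu(\psi)R_\psi(\ell)R'_\psi(\ell')\qquad\text{for all }\ell,\ell'\in W.
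\]
Letting $\psi$ tend to $\chi$ proves \eqref{eq:tensor}. Localization at each $\p$ is injective on $\Sel(\chi^{\pm1})$, so the map $\det$ is injective. Hence the right-hand side of \eqref{eq:tensor} is non-zero, and the remaining claim follows.
\end{proof}

\subsection{The constant field direction}
\begin{theorem}\label{thm:A}
Suppose $r_{\rm alg}\ge r$. Then $\PP_A^{\chi^{\pm1}}=\det(w_A^{\chi^{\pm1}})$ for unique elements $w_A^{\chi^{\pm1}}\in\wedge^rA(E_\cc)^{\chi^{\pm1}}$. They are non-zero exactly when $r_{\rm an}=r$, and
\[
\big\langle w_A^\chi,w_A^{\chi^{-1}}\big\rangle=\pm\,C_\chi\cdot\frac{L^{(r)}(A/E,\chi,1)}{r!}.
\]
\end{theorem}
\begin{proof}
Uniqueness holds because $\det$ is injective. Proposition \ref{prop:line}, with $\Sigma=\emptyset$, gives $r_{\rm an}\ge r_{\rm sel}$. If $r_{\rm sel}>r$, the points vanish by Theorem \ref{thm:B}, and so does $L^{(r)}(A/E,\chi,1)$.

Otherwise $r_{\rm alg}=r_{\rm sel}=r$. Choose a basis $(y_i)$ of $A(E_\cc)^\chi$ defined over $\Q(\chi)$. Let $y_i'$ be the image of $y_i$ under an element of $\Gal(E_\cc/F)$ that is non-trivial on $E$.

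We evaluate \eqref{eq:lead} at $\psi=\chi$ and $\lambda=\deg$. We have
\[
L(A/E,\chi e^{x\deg},1)=L\Big(A/E,\chi,1-\frac x{\log|\F|}\Big),\qquad e_\p(\chi e^{x\deg})=x\deg(\p)+O(x^2).
\]
Further, $\deg(q_\p)=\ord_\p(q_\p)\deg(\p)$. So \eqref{eq:interp} and Lemma \ref{lem:bock}(b) give
\[
\nu(\chi)=\pm\frac{e^2}{\prod_{\p\in S}\ord_\p(q_\p)}\cdot\frac{L^{(r)}(A/E,\chi,1)}{r!\,\det\langle y_i,y'_j\rangle}.
\]
The last quotient lies in $\Q(\chi)$, since its numerator and denominator both lie in $\Q(\chi)\cdot(\log|\F|)^r$. It is non-zero because $\nu(\chi)\neq0$. Hence $r_{\rm an}=r$.

By Theorem \ref{thm:B} we can write $\PP_A^\chi=bR_\chi$ and $\PP_A^{\chi^{-1}}=b'R'_\chi$, where $b,b'\in\Qb_p^\times$ satisfy
\[
bb'=\pm\,C_\chi\cdot\frac{L^{(r)}(A/E,\chi,1)}{r!\,\det\langle y_i,y'_j\rangle}\in\Q(\chi)^\times.
\]
By our choice of bases, $R'_\chi(\ell)$ is a constant in $\Q(\chi)^\times$ times $R_\chi((\ell_\p\circ\sigma_\p)_\p)$. So Lemma \ref{lem:conj} gives $b'/b\in\Q(\chi)^\times$. It follows that $b^2\in\Q(\chi)$, so $b$ and $b'$ are algebraic. The elements
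\[
w_A^\chi=b\cdot y_1\wedge\dots\wedge y_r,\qquad w_A^{\chi^{-1}}=b'\cdot y'_1\wedge\dots\wedge y'_r
\]
have the required properties.
\end{proof}

\end{document}
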